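\documentclass[leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Ranexp}{\R_{\mathrm{an},\exp}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\tl}{\trianglelefteq}
\newcommand{\ex}{\mathrm{e}}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

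\begin{document}

\title{On the Size of O-minimal Hardy Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an o-minimal expansion of the real field, is there a function that grows faster than all its definable functions? We show that ZFC does not decide whether the answer is always yes. Any $\aleph_1$ continuous functions are eventually exceeded by functions definable in a single o-minimal structure. Hence the Continuum Hypothesis gives an o-minimal structure whose Hardy field is cofinal among all continuous germs. Under the Open Coloring Axiom every o-minimal structure has a bound. Our method also gives, in ZFC, an o-minimal structure none of whose o-minimal expansions has a Hardy field with the Differential Intermediate Value Property.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Let $\C$ be the ring of germs at $+\infty$ of continuous real-valued functions. For $f,g\in\C$ we write $f\le g$ if $f(t)\le g(t)$ for all sufficiently large $t$. Call a set $S\subseteq\C$ {\bf bounded} if some $g\in\C$ satisfies $f\le g$ for all $f\in S$, and {\bf cofinal} if for each $g\in \C$ some $f\in S$ satisfies $g\le f$. A {\bf Hardy field} is a subfield of $\C$ that consists of differentiable germs and contains the derivatives of its elements.

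Maximal Hardy fields are large in two respects. First, they are unbounded; see~\cite{Bo86} and \cite[Section~5.4]{ADHmax}. Second, every maximal Hardy field $H$ {\bf has DIVP}, the Differential Intermediate Value Property: if $P$ is a differential polynomial over $H$, and $f<g$ in $H$ satisfy $P(f)<0<P(g)$, then $P$ has a zero in $H$ between $f$ and $g$. This theorem is due to Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADHth}. They had shown in~\cite{ADHivp} that among Liouville closed $H$-fields with small derivation, DIVP singles out those that are elementarily equivalent to the field $\T$ of transseries.

These results leave out composition, which is as basic to orders of infinity as differentiation. We say that $H$ is {\bf closed under composition} if $f\circ g\in H$ whenever $f,g\in H$ and $g\to+\infty$, and {\bf closed under inversion} if it contains the compositional inverse $g^{\inv}$ of each such $g$. The main source of Hardy fields with both properties is o-minimality. If $\cR$ is an o-minimal expansion of the real field, then the germs of the functions $\R\to\R$ definable in $\cR$ form such a Hardy field $H(\cR)$. Can $H(\cR)$ be as large as a maximal Hardy field, in either of the two respects?

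\medskip\noindent
Our main result, Theorem~\ref{growth}, concerns growth:

\medskip\noindent
{\it For any set $S$ of at most $\aleph_1$ germs in $\C$ there is an o-minimal expansion $\cR$ of $\Ranexp$ such that each germ in $S$ is bounded above by a germ in $H(\cR)$. In particular, if the Continuum Hypothesis \textup{(CH)} holds, then $H(\cR)$ is cofinal for some o-minimal~$\cR$.}

\medskip\noindent
One cannot replace $\aleph_1$ by $\aleph_2$ in ZFC. Indeed, Theorem~\ref{oca} says:

\medskip\noindent
{\it If the Open Coloring Axiom \textup{(OCA)} holds, then $H(\cR)$ is bounded for every o-minimal expansion $\cR$ of the real field.}

\medskip\noindent
Thus the statement that every o-minimal structure on the real field obeys some bound on growth is independent of ZFC. As to DIVP, there is an obstruction in ZFC, and it occurs already in order~$2$. This is Theorem~\ref{nodivp}:

\medskip\noindent
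{\it There are an o-minimal $\cR$ and $h\in H(\cR)$ such that $y''+y=h$ has no solution in any Hardy field extension of $H(\cR)$ that is closed under composition. No such extension has \textup{DIVP}.}

\medskip\noindent
So the extension theorem of~\cite{ADHth} has no analogue for o-minimal structures, nor for Hardy fields closed under composition. We do not claim that our cofinal Hardy fields are maximal, or that they have DIVP. We leave open whether CH yields a maximal Hardy field closed under composition.

\subsection*{Earlier work}
For three decades it was unknown whether an o-minimal structure can define a function that outgrows every iterate of $\exp$; see~\cite{DM}. Boshernitzan~\cite{Bo86} found such functions in Hardy fields, and Padgett~\cite{Pa} in a Hardy field closed under composition. Very recently Chernikov, Kaplan, and Padgett~\cite{CKP} settled the question: $\Ran$ remains o-minimal after adding, on a halfline, an analytic solution of Abel's equation $F(\ex^x)=F(x)+1$ with $F'>0$.

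We add a transfinite tower of functions, of which theirs is the first step after the logarithm. We do not use their theorem, but we take over its plan. This consists of the o-minimality test of Lion and Wilkie, passage to an ultrapower, Hermite interpolation at nearby arguments, and the recovery of iterated logarithms from derivatives of a slowly growing function. (The last device is in the spirit of~\cite{Bo86}.) The new ingredient is an inequality, Proposition~\ref{main}, that passes from each function in a tower to the next. Its hypotheses are weak enough that at limit stages we can prescribe the growth. We state it in terms of derivations, following the tradition of Ax~\cite{Ax}.

Transfinite towers of Abel functions were studied by \'Ecalle~\cite{Ec}, and formal counterparts appear in~\cite{DHK}. The gluing at limit stages is related to that of Sj\"odin~\cite{Sj}. The use of OCA adapts Todor\v{c}evi\'c's treatment of gaps in~\cite{To}.

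\section{Preliminaries}

\subsection*{Notation and terminology}
We let $i,j,k,m,n$ range over $\N=\{0,1,2,\dots\}$. The germ of the identity function is $x$, and ``smooth'' means $C^\infty$. The $n$th iterate of $f$ is $f^{[n]}$, with $f^{[0]}=x$, and $\log_n:=\log^{[n]}$. For a unit $z$ of a differential ring we put $z^\dagger:=z'/z$. ``Definable'' allows real parameters. As usual, $\Ran$ is the real field with all restricted analytic functions, and $\Ranexp=(\Ran,\exp)$.

\subsection*{Moderate germs}
A smooth germ $f\to+\infty$ is {\bf moderate} if $f'>0$ eventually and each of the germs $1/f', f,|f'|,|f''|,\dots$ is bounded above by a power of $x$. The set $\M$ of moderate germs contains $\log$ and $x+c$ for $c\in\R$. By the chain rule it is closed under composition. For smooth germs $f,u\to+\infty$ with $f',u'>0$ we define
$$f\tl u\quad:\Longleftrightarrow\quad f=\sigma\circ u\ \text{ for some $\sigma\in\M$}.$$
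This relation is reflexive and transitive.

For $k\ge1$, and with $d/du:=(1/u')\,d/dx$, put
$$\|f\|_{u,k}\ :=\ \max\big\{1/f_1,|f_1|,\dots,|f_k|\big\},\qquad f_j:=(d/du)^jf.$$
This is a function of the real variable, and it depends on $f$ only through $f'$. We have $f\tl u$ iff for every $k\ge1$ some power of $u$ eventually bounds $\|f\|_{u,k}$. The chain rule gives constants $c_k$ such that
\begin{equation}\label{chain}
\|f\|_{u,k}\ \le\ c_k\,\|f\|_{w,k}\,\|w\|_{u,k}^k
\end{equation}
wherever $f,u,w$ are smooth with positive derivatives.

\subsection*{A test for o-minimality}
We use the following combination of Lion's theorem on uniform finiteness of fibers~\cite{Lion} with Wilkie's theorem of the complement~\cite[Theorem~1.9]{Wi}.

\begin{fact}\label{LW}
For each $n$ let $\fF_n$ be a set of real analytic functions $\R^n\to\R$ containing the polynomials. Suppose $\fF=\bigcup_n\fF_n$ is closed under composition, under partial derivatives, and under reciprocals of nowhere vanishing functions. Suppose also that for all $n$, all $F\in(\fF_n)^n$, and all $b\in\R^n$ there are only finitely many $a\in\R^n$ such that $F(a)=b$ and the Jacobian matrix of $F$ at $a$ is invertible. Then the expansion of the real field by the functions in $\fF$ is o-minimal.
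\end{fact}

\subsection*{An ultrapower}
Fix an ultrapower $\U$ of $\R$ by a nonprincipal ultrafilter on~$\N$. Real functions extend to $\U$ and keep their names; a set $W\subseteq\R^n$ extends to ${}^*W\subseteq\U^n$. Let $v$ be the valuation on $\U$ whose valuation ring consists of the finite elements, and write $a\sim b$ if $a/b-1$ is infinitesimal. For finite $A\subseteq\U$ let $\rk A$ be its rank over $\R$ with respect to definable closure in the sense of $\Ran$. The next inequality follows from~\cite[Section~3]{DMM}.

\begin{fact}\label{valineq}
If $K$ is the $\Ran$-definable closure of a finite set $A\subseteq\U$, then $\dim_\Q v(K^\times)\le\rk A$.
\end{fact}

\noindent
Call $a\in\U$ {\bf large} if $a>\R$. Germs at $+\infty$ can be evaluated at large elements. For large $a$ we have the convex subring of $\U$ and its maximal ideal
$$\cO_a:=\{b:\ |b|\le a^n\text{ for some }n\},\qquad \fm_a:=\{b:\ |b|\le a^{-n}\text{ for all }n\}.$$
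If $b\in\cO_a$ is large, then $\cO_b\subseteq\cO_a$ and $\fm_a\subseteq\fm_b$. This applies to $b=f(a)$ for $f\in\M$. Large elements $a,b$ are {\bf close} if $a-b\in\fm_a$; this is an equivalence relation.

\begin{lemma}\label{close}
Let $a,b$ be large.
\begin{enumerate}
\item[(i)] If $a,b$ are close and $f\in\M$, then $f(a),f(b)$ are close.
\item[(ii)] If $a-b$ is finite, then $\log a,\log b$ are close.
\item[(iii)] If $\cO_a=\cO_b$, then $\log_3a,\log_3b$ are close.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Mean Value Theorem, in (i) we have $f(a)-f(b)\in\fm_a\subseteq\fm_{f(a)}$. In~(ii), $a(\log a-\log b)$ is finite, and $1/a\in\fm_{\log a}$. In (iii), $\log_2a-\log_2b$ is finite, so (ii) applies.
\end{proof}

\section{Towers}

\noindent
Let $\mu\ge1$ be an ordinal. A {\bf tower} of length $\mu$ is a family $(L_\alpha)_{\alpha<\mu}$ of moderate germs such that
\begin{enumerate}
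\item[(T1)] $L_0=\log$;
\item[(T2)] $L_{\alpha+1}\circ L_\alpha=L_{\alpha+1}-1$ whenever $\alpha+1<\mu$;
\item[(T3)] $L_\alpha\tl L_\beta^{[n]}$ whenever $\beta<\alpha<\mu$ and $n\in\N$.
\end{enumerate}
The tower is {\bf analytic} if each $L_\alpha$ is the germ of a real analytic function. In any tower we have $L_\alpha\tl\log$, so $L_\alpha\le\sqrt x$. For $1\le\alpha\le\mu$ put
$$\cL_\alpha\ :=\ \big\{L_\beta^{[n]}:\ \beta<\alpha,\ n\in\N\big\}.$$
Any two elements of $\cL_\alpha$ are comparable under $\tl$. If $\alpha<\mu$, then $L_\alpha\tl\ell$ for all $\ell\in\cL_\alpha$.

\begin{lemma}\label{succ}
Every analytic tower of length $\alpha+1$ extends to an analytic tower of length $\alpha+2$.
\end{lemma}
\begin{proof}
Put $L:=L_\alpha$. For large enough $c\in\R$, the germ $L^{\inv}$ is represented by an analytic map of $(c,\infty)$ into itself without fixed points or critical points. By~\cite[Theorem~4.2]{BD}, Abel's equation for such a map of $\R$, and hence for such a map of $(c,\infty)$, has an analytic solution without critical points. This gives an analytic germ $F\to+\infty$ with $F'>0$ and $F=F\circ L+1$.

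To see that $F$ is moderate, let $k\ge1$ and $B:=\|F\|_{x,k}$. Since $\|F\|_{L,k}=B\circ L$, we obtain from \eqref{chain} some $m$ and $t_0>1$ such that
$$B(t)\le t^mB\big(L(t)\big)\quad\text{and}\quad L(t)\le\sqrt t\qquad\text{for all }t\ge t_0.$$
Take $C\in\R$ with $B(t)\le Ct^{2m}$ on $[L(t_0),t_0]$. Induction on the number of applications of $L$ needed to reach this interval gives $B(t)\le Ct^{2m}$ for all $t\ge t_0$. So $F\in\M$. Finally, $F=(F+n)\circ L^{[n]}\tl L^{[n]}$, and $F\tl L\tl L_\beta^{[n]}$ for $\beta<\alpha$. Thus we can take $L_{\alpha+1}:=F$.
\end{proof}

\noindent
At limit stages there is no equation to solve, and we can go as slowly as we like.

\begin{lemma}\label{limit}
Let $(L_\alpha)_{\alpha<\mu}$ be an analytic tower whose length $\mu$ is a countable limit ordinal, and let $\phi\in\C$, $\phi\to+\infty$. Then the tower extends to an analytic tower of length $\mu+1$ with $L_\mu\le\phi$.
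\end{lemma}
\begin{proof}
Let $\beta_0<\beta_1<\cdots$ be cofinal in $\mu$, and put $u_n:=L_{\beta_n}$. It suffices to find an analytic germ $L\le\phi$ with $L\tl u_m$ for all $m$. We have $u_{m+1}\tl u_m\circ u_m\tl\log u_m$, so every power of $u_{m+1}$ is eventually less than $u_m$.

Fix a smooth nondecreasing $\chi\colon\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $n\ge1$ and $r\in\R$ let $F_{n,r}$ satisfy
$$F_{n,r}'\ =\ (1-\rho)\frac{u_{n-1}'}{u_{n-1}^2}+\rho\,\frac{u_n'}{u_n^2}+\rho',\qquad \rho:=\chi(u_n-r).$$
In the next few estimates, exponents and the meaning of ``eventually'' may depend on $k,m,n$, but not on $r$. We have
$$\frac{dF_{n,r}}{du_{n-1}}\ =\ \frac{1-\rho}{u_{n-1}^2}+\left(\frac{\rho}{u_n^2}+\chi'(u_n-r)\right)\frac{du_n}{du_{n-1}}.$$
Each derivative of $\chi$ is bounded and $u_n\tl u_{n-1}$, so a power of $u_{n-1}$ eventually bounds $\|F_{n,r}\|_{u_{n-1},k}$. Let $m\le n-2$. Since $u_{n-1}\tl u_{m+1}$, \eqref{chain} shows that a power of $u_{m+1}$ eventually bounds $\|F_{n,r}\|_{u_{m+1},k}$. Applying \eqref{chain} once more gives, eventually,
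\begin{equation}\label{uniform}
\|F_{n,r}\|_{u_m,k}\ \le\ u_m\,\|u_{m+1}\|_{u_m,k}^k.
\end{equation}
The right-hand side does not involve $n$ or $r$.

Now choose $t_1<t_2<\cdots$ tending to $+\infty$, and put $r_n:=u_n(t_n)$, such that:
\begin{itemize}
\item $u_0,\dots,u_n$ are smooth with positive derivative on $[t_n-1,\infty)$;
\item \eqref{uniform} holds on $[t_n,\infty)$ for all $r$, all $m\le n-2$, and $1\le k\le n$;
\item $u_{n-1}(t_n),u_n(t_n)\ge2^{n+1}$, and $u_n(t_{n+1})>r_n+1$;
\item $\phi\ge n+2$ on $[t_n,\infty)$.
\end{itemize}
Define $F$ on $[t_1,\infty)$ by $F(t_1)=0$ and $F'=F'_{n,r_n}$ on $[t_n,t_{n+1}]$. Just to the left of $t_{n+1}$, both $F'_{n,r_n}$ and $F'_{n+1,r_{n+1}}$ equal $u_n'/u_n^2$, so $F$ is smooth. On $[t_n,t_{n+1}]$ it increases by an amount between $1$ and $1+2^{-n}$. Hence $F\to+\infty$ and $F\le\phi-1$. By \eqref{uniform} we have $F\tl u_m$ for all $m$.

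Given positive reals $\varepsilon_n$, Whitney's approximation theorem~\cite[Lemma~6]{Wh} yields an analytic $L$ on $(t_1,\infty)$ with $|L^{(j)}-F^{(j)}|<\varepsilon_n$ on $[t_n,t_{n+1}]$ for $n\ge2$ and $j\le n$. Take $\varepsilon_n<1$ so small that this forces $L'>0$ and $\|L\|_{u_m,k}\le2\|F\|_{u_m,k}$ on that interval for $m\le n$ and $1\le k\le n$. Then $L$ is as required.
\end{proof}

\section{Slow jets}

\noindent
In this section and the next we fix a tower $(L_\alpha)_{\alpha<\mu}$, not necessarily analytic. For $1\le\alpha\le\mu$ and large $a,b$ we define
$$a\approx_\alpha b\quad:\Longleftrightarrow\quad L_\beta^{[m]}(a)\text{ and }L_\beta^{[n]}(b)\text{ are close for some $\beta<\alpha$ and $m,n$}.$$

\begin{lemma}\label{classes}
Let $a,b$ be large and $1\le\alpha\le\mu$.
\begin{enumerate}
\item[(i)] If $\beta<\gamma<\mu$ and $L_\beta^{[m]}(a)$, $L_\beta^{[n]}(b)$ are close, then so are $L_\gamma^{[2]}(a)$, $L_\gamma^{[2]}(b)$.
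\item[(ii)] The relation $\approx_\alpha$ is an equivalence relation. For any finite set $C$ of pairwise equivalent elements there are $\beta<\alpha$ and $n_y\in\N$ $(y\in C)$ such that the elements $L_\beta^{[n_y]}(y)$ are pairwise close. If $\alpha$ is a successor we can take $\alpha=\beta+1$, and if $\alpha$ is a limit we can take all $n_y$ equal.
\item[(iii)] Suppose $\alpha<\mu$ and $L_\alpha^{[m]}(a)\approx_\alpha L_\alpha^{[n]}(b)$. Then $a\approx_{\alpha+1}b$, and if $a=b$, then $m=n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply $L_{\beta+1}$. By (T2) and Lemma~\ref{close}(i), the elements $L_{\beta+1}(a)-m$ and $L_{\beta+1}(b)-n$ are close. So $\log L_{\beta+1}(a)$ and $\log L_{\beta+1}(b)$ are close, by Lemma~\ref{close}(ii). It remains to note that $L_\gamma^{[2]}\tl L_{\beta+1}^{[2]}\tl\log L_{\beta+1}$.

Part (ii) follows, since we may increase $\beta$ by (i), and we may increase $m$ and $n$ by the same amount by Lemma~\ref{close}(i). In (iii), $L_\alpha^{[m+2]}(a)$ and $L_\alpha^{[n+2]}(b)$ are close by (i). This gives $a\approx_{\alpha+1}b$, and the last claim holds because $L_\alpha\le\sqrt x$.
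\end{proof}

\noindent
For a subring $R\supseteq\Q$ of $\U$, let $G_k(R)$ be the group, under substitution modulo $t^{k+1}$, of the polynomials $p=p_1t+\dots+p_kt^k\in R[t]$ with $p_1\in R^\times$. The group $G_0(R)$ is trivial. We call the elements of $G_k(\U)$ {\bf $k$-jets}. A smooth germ $f$ with $f'>0$ has at each large $a$ the $k$-jet
$$J_af\ :=\ \sum_{j=1}^k\frac{f^{(j)}(a)}{j!}\,t^j,$$
where $k$ will be clear from the context. We have $J_a(f\circ g)=J_{g(a)}f\circ J_ag$, and if $f\in\M$, then $J_af\in G_k(\cO_a)$.

For $\ell\in\M$, a $k$-jet $p$ {\bf factors through $\ell$ at $a$} if
$$p\circ(J_a\ell)^{-1}\ \in\ G_k(\cO_{\ell(a)}).$$
In that case $p$ also factors at $a$ through every $\ell^*\in\M$ with $\ell\tl\ell^*$. For $1\le\alpha\le\mu$ we call $p$ {\bf $\alpha$-slow at $a$} if it factors at $a$ through every $\ell\in\cL_\alpha$. Thus $J_aL_\alpha$ is $\alpha$-slow at $a$ when $\alpha<\mu$.

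The next lemma turns several short jets at nearby points into one long slow jet.

\begin{lemma}\label{hermite}
Let $1\le\alpha<\mu$ and $L_\alpha=\Lambda\circ\ell+c$, where $\Lambda\in\M$, $\ell\in\cL_\alpha$, $c\in\R$. Let $a$ be large, and let $U$ be a set of $s$ pairwise close elements containing $u:=\ell(a)$. Let $K$ be a subfield of $\U$ containing $U$, all $\ell^{(j)}(a)$, and the elements $\Lambda^{(j)}(w)$ for $w\in U$, $j\le k$. Put $r:=(k+1)s-1$. Then some $p\in G_r(K)$ is $\alpha$-slow at $a$.
\end{lemma}
\begin{proof}
Let $P$ be the polynomial of degree at most $r$ with $P^{(j)}(w)=\Lambda^{(j)}(w)$ for $w\in U$ and $j\le k$. Its coefficients lie in $K$. Let $I$ be the smallest closed interval containing $U$; its length lies in $\fm_u$. By Rolle's Theorem and transfer, $(\Lambda-P)^{(j)}$ has a zero in $I$ for each $j\le r$. Also $(\Lambda-P)^{(r+1)}=\Lambda^{(r+1)}$ is bounded on $I$ by a power of $u$. Downward induction on $j$ now gives $(\Lambda-P)^{(j)}(u)\in\fm_u$ for $j\le r$. Hence
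$$q\ :=\ \sum_{j=1}^r\frac{P^{(j)}(u)}{j!}\,t^j\ \equiv\ J_u\Lambda\pmod{\fm_u},$$
so $q\in G_r(\cO_u)\cap G_r(K)$. Put $p:=q\circ J_a\ell\in G_r(K)$.

It suffices to show that $p$ factors at $a$ through each $\ell^*\in\cL_\alpha$ with $\ell^*\tl\ell$. Write $\ell^*=\sigma\circ\ell$ with $\sigma\in\M$. Since $J_u\sigma\in G_r(\cO_u)$, we have modulo $\fm_u$:
$$p\circ(J_a\ell^*)^{-1}\ =\ q\circ(J_u\sigma)^{-1}\ \equiv\ J_u\Lambda\circ(J_u\sigma)^{-1}\ =\ J_aL_\alpha\circ(J_a\ell^*)^{-1}.$$
The last jet lies in $G_r(\cO_{\ell^*(a)})$, and $\fm_u\subseteq\fm_{\ell^*(a)}$. So the first jet lies in that group as well.
\end{proof}

\noindent
At the bottom of the tower, each coefficient of a slow jet yields one more iterated logarithm.

\begin{lemma}\label{extract}
Let $k\ge1$, and let the $k$-jet $q$ be $1$-slow at $b$. Let $K$ be a subfield of $\U$ containing $b$, the coefficients of $q$, and $\log|q_1|$. Then for $j=0,\dots,k$ there is $z\in K$ with $z\sim\log_jb$.
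\end{lemma}
\begin{proof}
Put $b_j:=\log_jb$, $R_j:=\cO_{b_j}[[t]]$, and $I_j:=\fm_{b_j}[[t]]$. Then $I_j$ is an ideal of $R_j$, both are closed under $d/dt$, and $I_j\subseteq R_{j+1}\subseteq R_j$. In this proof a prime denotes $d/dt$.

Since $q$ factors through $\log_{k+2}$ at $b$, we have $q^{-1}=(J_b\log_{k+2})^{-1}\circ g$ with $g\in G_k(\cO_{b_{k+2}})$. View $g$ as a polynomial and define $E_j\in\U[[t]]$ by
$$E_{k+2}:=b_{k+2}+g,\qquad E_j:=b_j\exp(E_{j+1}-b_{j+1})\quad(j=k+1,\dots,0).$$
Then $E_j(0)=b_j$ and $E_0\equiv b+q^{-1}\pmod{t^{k+1}}$. Downward induction, using $1/b_j\in\fm_{b_{j+1}}$, gives $E_j\in R_j$ and $E_j'\in R_j^\times$ for $j\le k+2$, and
\begin{equation}\label{Ej}
E_j'=E_jE_{j+1}',\qquad 1/E_j,\ 1/E_j'\in I_{j+1}\qquad(j\le k+1).
\end{equation}

Say that a series is \emph{known to order $n$} if its coefficients of $t^0,\dots,t^n$ lie in $K$. Then $E_0$ is known to order $k$, so $E_1'=E_0^\dagger$ is known to order $k-1$. From $1/q_1=bE_1'(0)$ we get
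$$-\log|q_1|\ =\ b_1+e,\qquad e:=\log|E_1'(0)|\in\cO_{b_2}.$$
Hence $Z_1:=E_1+e$ is known to order $k$, and $Z_1\in E_1(1+I_2)$. Put $Z_{j+1}:=Z_j^\dagger$. We claim that for $2\le j\le k+1$, the series $Z_j$ is known to order $k+1-j$ and lies in $E_j'(1+I_{j+1})$.

For $j=2$ we have $Z_2\in E_2'+I_2\subseteq E_2'+R_3$, so \eqref{Ej} gives the claim. Suppose $2\le j\le k$ and $Z_j=E_j'V$ with $V\in1+I_{j+1}$. Then $Z_j=E_jE_{j+1}E_{j+2}'V$, so
$$Z_{j+1}\ =\ E_{j+1}'+E_{j+2}'+(E_{j+2}')^\dagger+V^\dagger\ \in\ E_{j+1}'+R_{j+2}\ \subseteq\ E_{j+1}'(1+I_{j+2}).$$
Each logarithmic derivative lowers the known order by at most one, so the claim holds.

Thus $K$ contains elements $z_j\sim E_j'(0)$ for $1\le j\le k+1$. By \eqref{Ej}, $z_j/z_{j+1}\sim b_j$ for $1\le j\le k$. For $j=0$ take $b$ itself.
\end{proof}

\section{Counting derivations}

\noindent
Let $\alpha\le\mu$. A subfield $K\supseteq\R$ of $\U$ is {\bf $\alpha$-closed} if it is definably closed in the sense of $\Ran$, and $L_\beta^{(j)}(y)\in K$ for all $\beta<\alpha$, all $j$, and all large $y\in K$. An {\bf $\alpha$-derivation} on such $K$ is a map $D\colon K\to\U$ such that
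\begin{enumerate}
\item[(D1)] $D\big(f(a)\big)=\sum_i(\partial f/\partial x_i)(a)\,Da_i$ for each $C^1$-function $f$ on an open set $W\subseteq\R^n$ that is definable in $\Ran$, and each $a\in K^n\cap{}^*W$;
\item[(D2)] $D\big(L_\beta^{(j)}(y)\big)=L_\beta^{(j+1)}(y)\,Dy$ for all $\beta<\alpha$, all $j$, and all large $y\in K$.
\end{enumerate}
The $\alpha$-derivations on $K$ form a vector space over $\U$. For finite $A\subseteq\U$, let $K_\alpha(A)$ be the smallest $\alpha$-closed field containing $A$, and let $\dim_\alpha A$ be the dimension of the space of $\alpha$-derivations on $K_\alpha(A)$.

Each element of $K_0(A)$ equals $f(a)$, where $a$ lists a basis of $A$ for definable closure and $f$ is an $\Ran$-definable $C^1$-function on an open set $W$ with $a\in{}^*W$. Two such functions that agree at $a$ agree near $a$. This has two consequences. First, $\dim_0A=\rk A$. Second, the kernel of an $\alpha$-derivation is $\alpha$-closed, so an $\alpha$-derivation on $K_\alpha(A)$ is determined by its restriction to $A$.

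\subsection*{Passing from $\alpha$ to $\alpha+1$}
Let $\alpha<\mu$, put $L:=L_\alpha$, and fix a finite set $A\subseteq\U$. For $k\in\N$ and a finite set $X$ of large elements, put
$$A(X,k):=A\cup\big\{L^{(j)}(y):\ y\in X,\ j\le k\big\},\qquad K(X,k):=K_\alpha\big(A(X,k)\big).$$
We call $(X,k)$ a {\bf stage} if $X$ can be listed as $y_1,\dots,y_n$ with $y_i\in K(\{y_1,\dots,y_{i-1}\},k)$ for all $i$. Order the stages by inclusion in $X$ and by size in $k$; they form a directed set. Increasing $k$, or adding to $X$ a large element of $K(X,k)$, turns a stage into a stage. So $K_{\alpha+1}(A)$ is the union of the fields $K(X,k)$ over all stages.

For a smooth germ $f$, a large $y$, and a derivation $D$ defined at $y$ and at $f^{(j)}(y)$, put
$$\varepsilon_j(f,y;D)\ :=\ D\big(f^{(j)}(y)\big)-f^{(j+1)}(y)\,Dy.$$
This is linear in $D$. An $\alpha$-derivation $D$ on $K(X,k)$ is {\bf compatible} if $\varepsilon_j(L,y;D)=0$ for all $y\in X$ and $j\le k$.

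\begin{lemma}\label{stage}
For all sufficiently large stages $(X,k)$ the following holds. If there are $e$ linear conditions on the $\alpha$-derivations on $K(X,k)$ that together imply compatibility, then $\dim_\alpha A(X,k)\le\dim_{\alpha+1}A+e$.
\end{lemma}
\begin{proof}
Induction along a listing of $X$ shows that a compatible derivation is determined by its restriction to $A$. These restrictions form a subspace $V(X,k)$ of $\U^A$, which decreases as the stage increases. So $V(X,k)$ is one and the same space $V$ for all sufficiently large stages. Each element of $V$ has a unique compatible extension at each of these stages. By uniqueness these extensions cohere, and their union is an $(\alpha+1)$-derivation on $K_{\alpha+1}(A)$. Hence $\dim V\le\dim_{\alpha+1}A$, and the lemma follows.
\end{proof}

\begin{lemma}\label{change}
Suppose $\alpha\ge1$ and $L=\Lambda\circ\ell+c$, where $\Lambda\in\M$, $\ell\in\cL_\alpha$, $c\in\R$. Let $(X,k)$ be a stage, $y\in X$, and $u:=\ell(y)$. Then $\Lambda^{(j)}(u)\in K(X,k)$ for $j\le k$. Moreover, for each $\alpha$-derivation $D$ on $K(X,k)$,
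$$\varepsilon_j(L,y;D)=0\text{ for all }j\le k\quad\Longleftrightarrow\quad\varepsilon_j(\Lambda,u;D)=0\text{ for all }j\le k.$$
\end{lemma}
\begin{proof}
By the chain rule,
$$(L-c)^{(j)}\ =\ \sum_{i\le j}P_{ji}\cdot(\Lambda^{(i)}\circ\ell),$$
where the $P_{ji}$ are polynomials in the derivatives of $\ell$, and $P_{jj}=(\ell')^j$. So $\big(P_{ji}(y)\big)$ is an invertible triangular matrix over $K(X,k)$, which gives the first claim. Since $\ell\in\cL_\alpha$, we have $Du=\ell'(y)Dy$ and $D\big(P_{ji}(y)\big)=P_{ji}'(y)Dy$. Apply $D$ to the displayed identity evaluated at $y$, and subtract $Dy$ times the derivative of that identity at $y$. The result is $\varepsilon_j(L,y;D)=\sum_{i\le j}P_{ji}(y)\,\varepsilon_i(\Lambda,u;D)$.
\end{proof}

\subsection*{The main inequality}
For o-minimality we need only the case $m=1$, $k_1=0$ of the next result. The general case is what makes the induction work.

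\begin{prop}\label{main}
Let $1\le\alpha\le\mu$ and let $A\subseteq\U$ be finite. Let $a_1,\dots,a_m\in K_\alpha(A)$ be large and pairwise inequivalent under $\approx_\alpha$. For $i=1,\dots,m$, let $p_i\in G_{k_i}\big(K_\alpha(A)\big)$ be $\alpha$-slow at $a_i$. Then
$$\dim_\alpha A\ \ge\ \sum_{i=1}^m(k_i+1).$$
\end{prop}
\begin{proof}
We use induction on $\alpha$.

\medskip\noindent
\emph{The case $\alpha=1$.} We consider the stages for the passage from $0$ to $1$, so $L=\log$. For a stage $(X,k)$, let $\Delta(X)$ be the $\Q$-linear span of $v(X)$. Since $\log'$ is a rational function, compatibility just says that $D\log y=Dy/y$ for $y\in X$. By (D1) this equation holds whenever $y>0$ and $vy=0$. It is also preserved under products, quotients, and roots. So it holds on $X$ as soon as it holds on a subset of $X$ whose valuations form a basis of $\Delta(X)$. By Fact~\ref{valineq} and Lemma~\ref{stage}, all sufficiently large stages therefore satisfy
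\begin{equation}\label{base}
\dim_\Q v\big(K(X,k)^\times\big)\ \le\ \dim_1A+\dim_\Q\Delta(X).
\end{equation}

If $k_i\ge1$, let $c_i$ be the reciprocal of the absolute value of the coefficient of $t$ in $p_i$. Since $p_i$ factors through $\log$ at $a_i$, we have $c_i/a_i\in\cO_{\log a_i}^\times$, so $c_i$ is large. Take a stage $(X_0,k)$ such that \eqref{base} holds for it and all larger stages, $K(X_0,k)$ contains the $a_i$ and the coefficients of the $p_i$, and $X_0$ contains the $c_i$.

By Lemma~\ref{close}(iii), the rings $\cO_{\log_na_i}$ for $n\in\N$ and $1\le i\le m$ are pairwise distinct. So the valuations $v(\log_na_i)$ lie in distinct archimedean classes, and are $\Q$-linearly independent. Their span meets $\Delta(X_0)$ in a finite-dimensional space. Take $N$ such that this space lies in the span of the $v(\log_na_i)$ with $n<N$, and put
$$X\ :=\ X_0\cup\{\log_na_i:\ n<N,\ 1\le i\le m\}.$$
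Then $(X,k)$ is a stage, and the $v(\log_na_i)$ with $n\ge N$ are linearly independent over $\Delta(X)$.

Fix $i$, and put $b:=\log_Na_i\in K(X,k)$. The jet $q:=p_i\circ(J_{a_i}\log_N)^{-1}$ is $1$-slow at $b$ and has its coefficients in $K(X,k)$. If $k_i\ge1$, then its coefficient $q_1$ of $t$ satisfies
$$\log|q_1|\ =\ -\log c_i+\sum_{n=1}^N\log_na_i\ \in\ K(X,k).$$
By Lemma~\ref{extract}, the group $v\big(K(X,k)^\times\big)$ contains $v(\log_{N+j}a_i)$ for $j=0,\dots,k_i$; this is also true when $k_i=0$. Hence the left-hand side of \eqref{base} is at least $\dim_\Q\Delta(X)+\sum_i(k_i+1)$, as required.

\medskip\noindent
\emph{From $\alpha\ge1$ to $\alpha+1$.} Let the $a_i$ and $p_i$ satisfy the hypotheses for $\alpha+1$, and put $L:=L_\alpha$. Take a stage $(X_0,k)$ such that Lemma~\ref{stage} applies to it and all larger stages, $k\ge k_i$ for all $i$, and $K(X_0,k)$ contains the $a_i$ and the coefficients of the~$p_i$.

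By Lemma~\ref{classes}(iii), the elements $L^{[n]}(a_i)$ for $n\in\N$ and $1\le i\le m$ are pairwise inequivalent under $\approx_\alpha$. So we can take $N$ such that none of the elements $b_i:=L^{[N]}(a_i)$ is equivalent to an element of $X_0$. Put
$$X\ :=\ X_0\cup\big\{L^{[n]}(a_i):\ n<N,\ 1\le i\le m\big\},\qquad K:=K(X,k).$$
Then $(X,k)$ is a stage. The $b_i$ lie in $K$, are pairwise inequivalent, and are inequivalent to all elements of $X$. The $k_i$-jet
$$q_i\ :=\ p_i\circ\big(J_{a_i}L^{[N]}\big)^{-1}$$
has its coefficients in $K$, because $k_i\le k$. Since $p_i$ factors through $L^{[N+1]}$ at $a_i$, the jet $q_i$ factors through $L$ at $b_i$. So $q_i$ is $\alpha$-slow at $b_i$.

Next let $C$ be one of the classes into which $\approx_\alpha$ divides $X$. Take $\beta$ and $n_y$ $(y\in C)$ as in Lemma~\ref{classes}(ii), and put $\ell_y:=L_\beta^{[n_y]}$. There is a single $\Lambda\in\M$ such that
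$$L\ =\ \Lambda\circ\ell_y+c_y\qquad\text{for all }y\in C,$$
with $c_y\in\R$. Indeed, if $\alpha=\beta+1$, then $\Lambda=L$ and $c_y=n_y$ will do, by (T2). If $\alpha$ is a limit, then the $\ell_y$ coincide and we use (T3).

Let $U:=\{\ell_y(y):y\in C\}\subseteq K$, and let $s_C$ be the number of distinct elements of $U$. By Lemma~\ref{change}, the compatibility conditions at all the points of $C$ amount to the $(k+1)s_C$ conditions $\varepsilon_j(\Lambda,u;D)=0$ for $u\in U$, $j\le k$. So Lemma~\ref{stage} gives
\begin{equation}\label{upper}
\dim_\alpha A(X,k)\ \le\ \dim_{\alpha+1}A+\sum_C(k+1)s_C.
\end{equation}

On the other hand, by Lemmas~\ref{change} and~\ref{hermite} each class $C$ contains a point at which there is an $\alpha$-slow jet over $K$ of order $(k+1)s_C-1$. These points, one for each $C$, together with $b_1,\dots,b_m$, are pairwise inequivalent under $\approx_\alpha$. The inductive assumption, applied to $A(X,k)$, gives
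$$\dim_\alpha A(X,k)\ \ge\ \sum_C(k+1)s_C+\sum_{i=1}^m(k_i+1).$$
Comparing this with \eqref{upper} finishes the step.

\medskip\noindent
\emph{The case that $\alpha$ is a limit.} Here $K_\alpha(A)=\bigcup_{\beta<\alpha}K_\beta(A)$. The restrictions to $A$ of the $\beta$-derivations on $K_\beta(A)$ form a subspace of $\U^A$ that decreases with $\beta$. So it is constant for all sufficiently large $\beta<\alpha$, and as in the proof of Lemma~\ref{stage} we get $\dim_\alpha A=\dim_\beta A$ for those $\beta$. Take such a $\beta\ge1$ for which $K_\beta(A)$ contains the $a_i$ and the coefficients of the $p_i$. The $a_i$ are inequivalent under $\approx_\beta$ and the $p_i$ are $\beta$-slow, so the inductive assumption applies.
\end{proof}

\begin{cor}\label{nonzero}
If $A\subseteq\U$ is finite and $A\not\subseteq\R$, then some $\mu$-derivation on $K_\mu(A)$ does not vanish on $A$.
\end{cor}
\begin{proof}
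The field $K_\mu(A)$ properly contains $\R$, so it has a large element. Apply Proposition~\ref{main} with $m=1$ and $k_1=0$.
\end{proof}

\section{Growth}

\noindent
In the next lemma the tower may depend on a finite set of points. We need this freedom only in Section~\ref{sec:divp}.

\begin{lemma}\label{criterion}
Let $\mathcal G$ be a set of analytic germs. Suppose that for each finite set $Y$ of large elements there is a tower, of some length $\mu$, with the following property: for each $\mu$-closed $K$ and each $\mu$-derivation $D$ on $K$,
$$g^{(j)}(y)\in K\quad\text{and}\quad\varepsilon_j(g,y;D)=0\qquad(g\in\mathcal G,\ y\in Y\cap K,\ j\in\N).$$
Then $\mathcal G\subseteq H(\cR)$ for some o-minimal expansion $\cR$ of $\Ran$.
\end{lemma}
\begin{proof}
Represent each $g\in\mathcal G$ by an analytic function on $(c_g-1,\infty)$. Take as generators the analytic functions $\R^n\to\R$ definable in $\Ran$, together with the functions $t\mapsto g^{(j)}(c_g+t^2)$ on $\R$. Let $\fF$ be their closure under composition and under reciprocals of nowhere vanishing functions. Then $\fF$ is closed under partial derivatives. The expansion $\cR$ of the real field by $\fF$ defines each $g\in\mathcal G$ on a halfline. It also defines all restricted analytic functions, as one sees by substituting $t/\sqrt{1+t^2}$ for each variable. So it remains to check the finiteness condition in Fact~\ref{LW}.

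Let $F\in(\fF_n)^n$ and $b\in\R^n$. Let $a\in\U^n$ be such that $F(a)=b$ and the Jacobian matrix of $F$ at $a$ is invertible. Express $F$ in terms of the generators, and let $Y$ be the finite set of large elements at which some $g^{(j)}$ is evaluated in computing $F(a)$. Take a tower for $Y$ as in the hypothesis, and put $A:=\{a_1,\dots,a_n\}$.

Let $D$ be a $\mu$-derivation on $K_\mu(A)$. By induction along the computation of $F(a)$, all intermediate values lie in $K_\mu(A)$, and $D$ obeys the chain rule at each step. Here we use the hypothesis when $g^{(j)}$ is evaluated at a large element. At a finite element we use (D1), which applies because an analytic function on $\R$ is definable in $\Ran$ on each bounded interval. Hence the Jacobian matrix annihilates $(Da_1,\dots,Da_n)$, so $D$ vanishes on $A$. Corollary~\ref{nonzero} now gives $a\in\R^n$.

Thus the set of nonsingular solutions of $F(a)=b$ in $\R^n$ acquires no new points in $\U^n$, and is therefore finite.
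\end{proof}

\begin{cor}\label{towers}
The germs of any analytic tower lie in $H(\cR)$ for some o-minimal expansion $\cR$ of $\Ranexp$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{criterion}, using the given tower for every $Y$. The resulting structure defines $\log$ on a halfline, and hence defines $\exp$.
\end{proof}

\begin{theorem}\label{growth}
Let $S\subseteq\C$ have cardinality at most $\aleph_1$. Then there is an o-minimal expansion $\cR$ of $\Ranexp$ such that for each $g\in S$ there is $f\in H(\cR)$ with $g\le f$.
\end{theorem}
\begin{proof}
We may assume that $S\ne\emptyset$ and that each germ in $S$ is strictly increasing and tends to $+\infty$. List $S$ as $(g_\lambda)$, with $\lambda$ ranging over the countable limit ordinals. Using Lemmas~\ref{succ} and~\ref{limit}, build by recursion an analytic tower of length $\omega_1$ with $L_\lambda\le g_\lambda^{\inv}$ for each such $\lambda$. Take $\cR$ as in Corollary~\ref{towers}. Then $g_\lambda\le L_\lambda^{\inv}\in H(\cR)$.
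\end{proof}

\subsection*{The Open Coloring Axiom}
Let $\mathfrak b$ and $\mathfrak d$ be the least cardinalities of an unbounded subset and of a cofinal subset of $\C$, respectively. These are the usual bounding and dominating numbers.

By OCA we mean the following axiom from~\cite[Chapter~8]{To}: a graph on a separable metrizable space whose edge relation is open either has an uncountable complete subgraph, or its vertex set is a countable union of sets containing no edges. It is shown in~\cite{To} that OCA is consistent relative to ZFC and implies $\mathfrak b=\aleph_2$.

\begin{theorem}\label{oca}
Assume \textup{OCA}. Then every Hardy field $H$ that is closed under inversion is bounded.
\end{theorem}
\begin{proof}
Put $X:=\{\ell\in H:\ell\to+\infty\}$; we may assume $X\ne\emptyset$. Inversion reverses the ordering of $X$. So if $X$ has a coinitial subset of cardinality at most $\aleph_1$, then it has a cofinal one, and $H$ is bounded because $\mathfrak b>\aleph_1$. We may therefore assume that each subset of $X$ of cardinality at most $\aleph_1$ has a strict lower bound in $X$.

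For $\ell\in X$ and sufficiently large $n$ put
$$a_\ell(n):=\frac1{\ell(n)}-\frac1{\ell(n+1)},\qquad b_\ell(n):=\ell(n+1)-\ell(n).$$
Let $\ell,\ell^*\in X$. The germ $\ell+1/\ell^*$ lies in $X$, so it is eventually strictly increasing. Hence $a_{\ell^*}(n)<b_\ell(n)$ eventually. If $\ell^*<\ell$, then $1/\ell^*-1/\ell$ is positive and tends to $0$, so it is eventually strictly decreasing. Hence in that case $a_\ell(n)<a_{\ell^*}(n)$ eventually.

Choose the initial values so that $0\le a_\ell(n)<b_\ell(n)$ for all $n$, and put $I_\ell(n):=[a_\ell(n),b_\ell(n)]$. Give $X$ the topology induced by the injection $\ell\mapsto(a_\ell,b_\ell)$ into $\R^\N\times\R^\N$. Join $\ell$ and $\ell^*$ by an edge if $I_\ell(n)\cap I_{\ell^*}(n)=\emptyset$ for some $n$. This edge relation is open.

Let $Y\subseteq X$ have cardinality $\aleph_1$, and take $\ell^*\in X$ with $\ell^*<Y$. For each $\ell\in Y$ there is a sequence $(c_n)$ with $c_n\in I_\ell(n)$ for all $n$ that is obtained from $a_{\ell^*}$ by replacing finitely many terms by rational numbers. There are only countably many such sequences. So two elements of $Y$ share one, and these two are not joined. Thus there is no uncountable complete subgraph.

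By OCA, $X$ is a countable union of sets without edges. One of these sets, $Z$, is coinitial in $X$, since countable subsets of $X$ have strict lower bounds. Put $c(n):=\sup_{\ell\in Z}a_\ell(n)$. Then $c(n)\in I_\ell(n)$ for all $\ell\in Z$ and all $n$. Define
$$\phi(n):=\frac12\sum_{m<n}c(m)\ \text{ if }\sum_mc(m)=\infty,\qquad\phi(n):=\Big(\sum_{m\ge n}c(m)\Big)^{-1}\ \text{ otherwise}.$$
In both cases $\phi(n)\to+\infty$. Telescoping the $b_\ell$ in the first case, and the $a_\ell$ in the second, gives $\phi(n)\le\ell(n)$ eventually for each $\ell\in Z$, and hence for each $\ell\in X$.

For $f\in X$ we take $\ell=f^{\inv}$ and get $f\big(\phi(n)\big)\le n$ eventually. So $f(t)\le\min\{n:\phi(n)\ge t\}$ for all sufficiently large $t$. The right-hand side does not depend on $f$ and is bounded above by a continuous function. Hence $H$ is bounded.
\end{proof}

\begin{cor}\label{indep}
Let $\cR$ range over the o-minimal expansions of the real field.
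\begin{enumerate}
\item[(i)] If $\mathfrak d=\aleph_1$, in particular under \textup{CH}, then some $H(\cR)$ is cofinal.
\item[(ii)] If $\mathfrak b=\aleph_1<\mathfrak d$, then some $H(\cR)$ is unbounded, but none is cofinal.
\item[(iii)] If \textup{OCA} holds, then every $H(\cR)$ is bounded.
\end{enumerate}
Thus if \textup{ZFC} is consistent, it does not decide whether all $H(\cR)$ are bounded.
\end{cor}
\begin{proof}
The existence claims follow from Theorem~\ref{growth}, and (iii) follows from Theorem~\ref{oca}. Suppose $H(\cR)$ is cofinal. Then it has an unbounded subset of cardinality~$\mathfrak b$. Since $H(\cR)$ is totally ordered, this subset is cofinal in $H(\cR)$, and hence in $\C$. So $\mathfrak d=\mathfrak b$, which gives the rest of (ii).
\end{proof}

\section{DIVP}\label{sec:divp}

\noindent
Boshernitzan~\cite{Bo87} showed that every solution of $y''+y=\ex^{x^2}$ lies in some Hardy field, although any two solutions differ by an oscillating germ. We hide an oscillation in a similar way, but so that solving the equation and then translating brings it to light.

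\begin{theorem}\label{nodivp}
There are an o-minimal expansion $\cR$ of $\Ranexp$ and $h\in H(\cR)$ such that $y''+y=h$ has no solution in any Hardy field $H\supseteq H(\cR)$ that is closed under $y\mapsto y\circ(x+\pi)$. No such $H$ has \textup{DIVP}.
\end{theorem}
\begin{proof}
By Lemmas~\ref{succ} and~\ref{limit} there is an analytic tower of length $\omega+1$. Put $L:=L_\omega$, and
$$G:=\ex^xL,\qquad f:=G+G\circ(x+\pi),\qquad h:=G''+G+\sin x.$$
We first check that $\mathcal G:=\{\log,\ \ex^{-x}f,\ \ex^{-x}h\}$ satisfies the hypothesis of Lemma~\ref{criterion}.

Let $Y$ be a finite set of large elements. Modulo $\pi\,{}^*\Z$ these have only finitely many standard parts. So there is a closed real interval $I$ with nonempty interior such that $Y\subseteq{}^*W$, where $W:=\R\setminus(I+\pi\Z)$. Take a smooth function $\theta$ of period $\pi$ with $\theta'=1$ on $W$, and put $\eta:=-\frac12\theta\cos x$. Then
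$$\eta+\eta\circ(x+\pi)=0\ \text{ on }\R,\qquad\eta''+\eta=\sin x\ \text{ on }W.$$
Put $\widetilde L:=L+\ex^{-x}\eta$. All derivatives of $\eta$ are bounded. So for $u=L_n$ and any $j$, the germ $(d/du)^j(\ex^{-x}\eta)$ is bounded in absolute value by a power of $x$ times $\ex^{-x}$, and hence by every power of $1/u$. Thus $\widetilde L\tl L_n$ for all $n$, and replacing $L_\omega$ by $\widetilde L$ gives another tower of length $\omega+1$. For all sufficiently large arguments,
$$\ex^{-x}f\ =\ \widetilde L+\ex^\pi\cdot\widetilde L\circ(x+\pi),\qquad\text{and on $W$,}\quad\ex^{-x}h\ =\ \widetilde L''+2\widetilde L'+2\widetilde L.$$
Since $W$ is open, these identities and their derivatives hold at the points of $Y$. So the new tower has the property required for $Y$. Lemma~\ref{criterion} now gives an o-minimal expansion $\cR$ of $\Ranexp$ with $f,h\in H(\cR)$.

Let $H\supseteq H(\cR)$ be a Hardy field closed under translation by $\pi$, and suppose $y\in H$ satisfies $y''+y=h$. Then
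$$y\ =\ G-\tfrac12x\cos x+c_1\cos x+c_2\sin x\qquad(c_1,c_2\in\R).$$
Hence $H$ contains $y+y\circ(x+\pi)-f=\frac\pi2\cos x$, which is impossible in a Hardy field.

Finally, $L\tl\log$ gives $L',L''\to0$. So $h/(2\ex^xL)\to1$, and thus $0<h<\ex^{2x}$. The differential polynomial $P(Y):=Y''+Y-h$ therefore satisfies $P(0)<0<P(\ex^{2x})$, but has no zero in $H$.
\end{proof}

\noindent
Maximal Hardy fields have DIVP by~\cite{ADHth}, and $\T$ has DIVP by~\cite{ADHivp}. Since DIVP is expressed by a set of first-order sentences, we obtain:

\begin{cor}
Let $\cR$ be as in Theorem~\ref{nodivp}. Then $H(\cR)$ is closed under composition, but no maximal Hardy field containing it is. No o-minimal expansion of $\cR$ has a Hardy field that is elementarily equivalent to $\T$ as an ordered differential field.
\end{cor}

\begin{thebibliography}{99}

\bibitem{ADHivp} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{On a differential intermediate value property}, arXiv preprint, May 2021.

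\bibitem{ADHmax} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{Maximal Hardy fields}, arXiv:2304.10846.

\bibitem{ADHth} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{The theory of maximal Hardy fields}, arXiv:2408.05232.

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) {\bf 93} (1971), 252--268.

\bibitem{BD} J. Bonet, P. Doma\'nski, \emph{Abel's functional equation and eigenvalues of composition operators on spaces of real analytic functions}, Integral Equations Operator Theory {\bf 81} (2015), 455--482.

\bibitem{Bo86} M. Boshernitzan, \emph{Hardy fields and existence of transexponential functions}, Aequationes Math. {\bf 30} (1986), 258--280.

\bibitem{Bo87} M. Boshernitzan, \emph{Second order differential equations over Hardy fields}, J. London Math. Soc. (2) {\bf 35} (1987), 109--120.

\bibitem{CKP} A. Chernikov, E. Kaplan, A. Padgett, \emph{A transexponential o-minimal structure}, arXiv:2612.33644.

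\bibitem{DHK} L. van den Dries, J. van der Hoeven, E. Kaplan, \emph{Logarithmic hyperseries}, Trans. Amer. Math. Soc. {\bf 372} (2019), 5199--5241.

\bibitem{DMM} L. van den Dries, A. Macintyre, D. Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. (2) {\bf 140} (1994), 183--205.

\bibitem{DM} L. van den Dries, C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.

\bibitem{Ec} J. \'Ecalle, \emph{The natural growth scale}, in: Algebraic Combinatorics, Resurgence, Moulds and Applications (CARMA), vol.~1, European Mathematical Society, 2020.

\bibitem{Lion} J.-M. Lion, \emph{Finitude simple et structures o-minimales}, J. Symbolic Logic {\bf 67} (2002), 1616--1622.

\bibitem{Pa} A. Padgett, \emph{Sublogarithmic-transexponential series}, arXiv:2211.06736.

\bibitem{Sj} G. Sj\"odin, \emph{Hardy-fields}, Ark. Mat. {\bf 8} (1971), 217--237.

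\bibitem{To} S. Todor\v{c}evi\'c, \emph{Partition Problems in Topology}, Contemp. Math., vol.~84, Amer. Math. Soc., 1989.

\bibitem{Wh} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. {\bf 36} (1934), 63--89.

\bibitem{Wi} A. J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. (N.S.) {\bf 5} (1999), 397--421.

\end{thebibliography}

\end{document}
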